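\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Boundary of Quasi-periodic Motion in the Spatial Lunar Three-body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For arbitrary masses, we determine how eccentric the outer orbit of the spatial lunar three-body problem can be before its KAM tori disappear. If $q$ is the outer pericentre distance, the threshold as $q/a_1\to\infty$ is
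$$\log\frac{a_2}{a_1}\sim\frac{4\sqrt2}{15}\sqrt{\frac{m_0+m_1}{m_0+m_1+m_2}}\,\Bigl(\frac q{a_1}\Bigr)^{3/2}.$$
Below it, most motions are quasi-periodic. Above it, the primary tori fill a vanishing proportion of the phase space and the outer energy performs a random walk. When $\log(a_2/a_1)$ exceeds $5/2$ times the threshold, the third body escapes with probability tending to one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the lunar three-body problem a body $m_2$ revolves far away around a binary $m_0,m_1$. Let $a_1,a_2$ be the inner and outer semi major axes and $q$ the outer pericentre distance. Building on the work of Lidov and Ziglin \cite{LZ}, Zhao \cite{Z} proved that a set of positive measure of such motions is quasi-periodic when $a_1/a_2$ is small and the outer eccentricity is kept away from $1$. One cannot expect this to continue as $a_2$ grows with $q$ fixed, because a weakly bound body is expelled by a very small gain of energy. The stability problem for hierarchical triples asks where the transition takes place. We locate the end of the KAM region, with the sharp constant, in the limit $q/a_1\to\infty$.

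Fix the masses and a negative energy, and let the angular momentum be large. When $a_2\gg q$, the energy and the angular momentum determine $a_1$ and $q$ up to small relative errors. Our large parameter is
\begin{equation}\label{K}
K=\frac{2\sqrt2}{3}\sqrt{\frac{m_0+m_1}{m_0+m_1+m_2}}\,\Bigl(\frac q{a_1}\Bigr)^{3/2}.
\end{equation}
After reduction of the symmetries, the states of the energy level with the third body at its apocentre form a section $\cA$ of dimension $6$. Its coordinates are the inner action $\Lambda$, which determines $a_2$, the inner mean longitude $\lambda$, and a point $z$ of a domain $\cZ\subset\R^4$, which describes the shape and orientation of the inner ellipse. We choose the initial condition at random, for the normalized symplectic volume on
$$\{A\le a_2/a_1\le 2A\}\subset\cA .$$
All inner eccentricities and all mutual inclinations are allowed.

The quadrupolar (Lidov--Kozai) system has action-angle coordinates $(Y,y)$ on an open set $\cZ'\subset\cZ$ of full measure (Section \ref{sec:quad}). By a \emph{primary torus} we mean a Lagrangian torus in $\cA$ which is invariant under the passage from one apocentre to the next and on which $(\Lambda,Y)$ is a $C^1$ function of $(\lambda,y)$.

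\begin{theo}\label{main}
Let $m_0,m_1,m_2>0$ be arbitrary. Let $K\to\infty$ and $K^{-1}\log A\to\theta\in(0,\infty)$.
\begin{enumerate}
\item If $\theta<2/5$, then with probability tending to $1$ the initial condition lies on an analytic primary torus, and the motion is bounded, free of collisions and quasi-periodic.
\item If $\theta>2/5$, then for every compact $\mathcal D\subset\cZ'$ and every $\Theta>1$, the probability of lying on a primary torus contained in $\{z\in\mathcal D,\ e^{K/\Theta}\le a_2/a_1\le e^{\Theta K}\}$ tends to $0$.
\item If $2/5<\theta<1$, the changes of the outer energy in any fixed number of successive revolutions, divided by a factor $e^{-(1+o(1))K}$ which depends only on the initial $z$, converge in law to $\sin\Omega_1,\sin\Omega_2,\dots$, where the angles $\Omega_n$ are independent and uniform.
\item If $\theta>1$, the probability that the third body escapes to infinity after at most $n$ pericentre passages tends to $1-\binom{2n}{n}4^{-n}$. In particular the probability of escape tends to $1$.
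\end{enumerate}
\end{theo}

Up to an arbitrarily small probability, the tori of (1) lie in a region of the kind considered in (2). Thus $2/5$ is the exact threshold for these tori. For given $a_2/a_1$, the values of $q$ at which (1) and (4) begin to apply differ by the factor $(5/2)^{2/3}\approx1.84$. We do not prove that most orbits escape when $2/5<\theta\le1$, although we expect it. Statement (2) does not concern secondary tori inside resonances.

The number $2/5$ has a simple origin. At a pericentre passage the two orbits exchange an energy of order $e^{-K}$. Kepler's third law turns this into a shift of order $a_2^{5/2}e^{-K}$ of the inner phase at the next passage, and the tori survive as long as this shift is small. The main work is to prove that the exchange has exactly this exponential order in the full problem (Section \ref{sec:kick}). The upper bound comes from a continuation in complex time. For the lower bound we compute at a single point, the circular coplanar binary, and then carry the result to most eccentricities and inclinations by subharmonicity. For (1) we apply a reversible KAM theorem to a high iterate of the return map. This avoids the very different sizes of the terms of the symplectic form. For (2) we use the Maslov index, which needs no convexity.

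Quasi-periodic motions in the lunar problem were constructed in \cite{JM,F,Z}, and Qin and Li \cite{QL} have recently treated any number of bodies with arbitrary masses. These works do not consider nearly parabolic orbits. The exponent $2/5$ was predicted for the restricted planar circular problem by Petrosky \cite{P}, from the Kepler map and Chirikov's overlap criterion; the constant $4\sqrt2/15$ appears in Shevchenko \cite[(13)]{S}. The order of the energy exchange was computed formally by Heggie \cite{H} and Roy and Haddow \cite{RH}, and the random walk is the model of Mushkin and Katz \cite{MK}. The empirical criterion of Mardling and Aarseth \cite{MA}, extrapolated to our regime, would give a power law for the threshold instead of an exponential. On the rigorous side, Galante and Kaloshin \cite{GK} excluded invariant curves at high eccentricity in a restricted Sun--Jupiter problem. Guardia, Mart\'in and Seara \cite{GMS} computed the exponentially small splitting at parabolic infinity in the restricted planar circular problem and, with Paradela \cite{GMPS}, in the planar problem with a nearly circular binary of unequal masses. The choice of complex domain in Appendix \ref{app:low} follows their idea. The use of complex time for adiabatic invariants is classical; see \cite{N2}.

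\section{Hamiltonian Formalism}

\subsection{Jacobi coordinates and elimination of the nodes}
Let $Q_1$ be the relative position of the binary and $Q_2$ the position of $m_2$ with respect to its centre of mass. Put $\mu_1=m_0m_1$. We choose units in which the gravitational constant is $1$, $m_0+m_1=1$, and the total energy is $-\mu_1/2$. Put $M=1+m_2$, $\mu_2=m_2/M$ and $\beta=\mu_1/\mu_2$. The Hamiltonian is the sum of two Keplerian Hamiltonians and of $-\mu_1m_2U$, where
$$U=\sum_{n\ge2}\bigl(m_0^{n-1}+(-1)^nm_1^{n-1}\bigr)P_n\bigl(\cos\angle(Q_1,Q_2)\bigr)\frac{|Q_1|^n}{|Q_2|^{n+1}} .$$
The first coefficient of this series equals $1$. We write the length of the total angular momentum as $\mu_2c$. The precise meaning of \eqref{K} is
$$a_1=1,\qquad q=\frac{c^2}{2M},\qquad K=\frac{c^3}{3M^2};\qquad\text{thus } c\asymp K^{1/3},\quad q\asymp K^{2/3}.$$

Let $r=|Q_2|$, $v=\dot r$ and $\Gamma=|Q_2\times\dot Q_2|$. For the osculating inner ellipse, of eccentricity $e$, let $\Lambda$ be the square root of the semi major axis, $G=\Lambda\sqrt{1-e^2}$, and $l$ the mean anomaly. Let $g$ be the argument of pericentre, measured from the ascending node on the outer orbital plane, and $h$ the angle from $Q_2$ to this node. Put $H=(c-\Gamma)/\beta$. We divide the Hamiltonian and the symplectic form by $\mu_1$. After Jacobi's elimination of the nodes, $(\Lambda,l)$, $(G,g)$, $(H,h)$, $(v/\beta,r)$ are conjugate pairs, and the mutual inclination $i$ is given by
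\begin{equation}\label{incl}
\sin^2\frac i2=\frac{G-H}{2G}\cdot\frac{c+\Gamma+\beta G}{2\Gamma}.
\end{equation}
We pass to the Poincar\'e variables $\lambda=l+g+h$ and $\zeta=(\xi_1,\eta_1,\xi_2,\eta_2)$, where
$$\xi_1+\ii\eta_1=\sqrt{2(\Lambda-G)}\,e^{-\ii(g+h)},\qquad \xi_2+\ii\eta_2=\sqrt{2(G-H)}\,e^{-\ii h}.$$
The Liouville form becomes $\Lambda\,d\lambda+\vartheta$, with $\vartheta=\beta^{-1}v\,dr+\vartheta_0$ and $\vartheta_0=\sum\xi_jd\eta_j$. The Hamiltonian becomes
\begin{equation}\label{ham}
-\frac1{2\Lambda^2}+\frac E\beta-m_2U,\qquad E=\frac{v^2}2+\frac{\Gamma^2}{2r^2}-\frac Mr,\qquad \Gamma=c-\beta\Bigl(\Lambda-\frac{\zeta\cdot\zeta}2\Bigr),
\end{equation}
and we work on its level $-1/2$.

For $\Lambda=1$, the conditions $e<1$ and $i<\pi$ define the ellipsoid $\cZ=\{2(\xi_1^2+\eta_1^2)+\xi_2^2+\eta_2^2<4\}$. Let $x$ be the vector $Q_1$ in the orthonormal frame with first axis $Q_2$ and third axis $Q_2\times\dot Q_2$. The last factor in \eqref{incl} is analytic and equal to $1+O(1/c)$. So, as for the usual Poincar\'e variables, $x$ is analytic in $(\Lambda,\lambda,\zeta,1/c)$ for $\Lambda$ near $1$, $\zeta\in\cZ$ and $c$ large. Let $R_\alpha$ add $\alpha$ to $h$, and hence to $\lambda$. It rotates $x$ by $\alpha$ about the third axis. The system is reversed by the two involutions which change the sign of $v$ and $\lambda$ and act on the secular angles by
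\begin{equation}\label{rev}
(g,h)\mapsto(-g,-h),\qquad (g,h)\mapsto(\pi-g,\pi-h).
\end{equation}

\emph{Conventions.} It suffices to prove Theorem \ref{main} for $z$ in a compact ellipsoid $\cZ_0\subset\cZ$ homothetic to $\cZ$, and for $\Theta>\max(\theta,1/\theta,2)$. We fix both. Let $Z_j$ be the complex $j\sigma$-neighborhood of $\cZ_0$. We take $\sigma>0$ so small that $x$ is holomorphic and bounded for $|\Lambda-1|<12\sigma$, $|\Im\lambda|<12\sigma$, $\zeta\in Z_{12}$. By equivariance, $x$ continues to the images of this domain under $R_\alpha$ with $\alpha$ complex. Implied constants are independent of $K$.

\subsection{The inner longitude as time}
Put $u=(r,v,\zeta)$ and solve the energy equation for $\Lambda$:
\begin{equation}\label{W}
\Lambda=I(u)+W(u,\lambda),\qquad W=\frac{m_2U}{I^{-3}-\Gamma/r^2}+O(r^{-6}).
\end{equation}
Here $I$ is the solution for $U=0$. The orbits are the characteristics of the Poincar\'e--Cartan form $\Lambda\,d\lambda+\vartheta$. That is, $du/d\lambda=X_\Lambda$, where $X_F$ denotes the Hamiltonian vector field of $-F$.

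For $U=0$, let $u(s,I,z)$ be the state reached when $\lambda$ has increased by $s$ since an outer pericentre at which $\zeta=z$. If $t$ is the elapsed time and $f$ the outer true anomaly, then
$$s=I^{-3}t-f,\qquad \zeta=R_{-f}z,\qquad E=\tfrac\beta2(I^{-2}-1).$$
For $I>1$ the outer orbit is an ellipse. Its semi major axis and its period in $s$ are
$$a(I)=\frac{M}{\beta(1-I^{-2})},\qquad \Phi(I)=2\pi I^{-3}M^{-1/2}a(I)^{3/2}-2\pi,\qquad -\Phi'\asymp a^{5/2}.$$
We call $I$, $\varphi=\lambda-s$ and $z$ the \emph{osculating elements}. Up to an exact form, the Poincar\'e--Cartan form is $I\,d\varphi+\vartheta_0(z)+W\,d\lambda$. Regarding $W$ as a function of $(s,I,z,\lambda)$, we have
\begin{equation}\label{osc}
\frac{dI}{d\lambda}=-\partial_sW,\qquad\frac{d\varphi}{d\lambda}=-\partial_IW,\qquad\frac{dz}{d\lambda}=X_W .
\end{equation}

\begin{lem}\label{kep}
There is $\epsilon_0>0$ with the following property. Let $1\le I_*\le1+K^{-2}$, let $s_*$ be real with $|s_*|\le\Phi(I_*)/2$, where $\Phi(1)=\infty$, and put $\ell=(K+|s_*|)^{2/3}$. Then $u(s,I,z)$ is holomorphic for
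$$|s-s_*|<\epsilon_0\ell^{3/2},\qquad|I-I_*|<\epsilon_0/\ell,\qquad z\in Z_{10}.$$
There $|r|\asymp\ell$, $v=O(\ell^{-1/2})$, and $\zeta$ is within $\sigma/2$ of a real rotation of $z$. Hence $W=O(\ell^{-3})$, and each derivative in $s$, $I$ or $z$ multiplies this bound by $\ell^{-3/2}$, $\ell$ or $1$ respectively.
\end{lem}
\begin{proof}
Rescale lengths by $\ell$ and times by $\ell^{3/2}$. The real Keplerian data $(t,E,\Gamma)$ then lie in a fixed compact set on which $r>0$ and the eccentricity is near $1$. In terms of the universal anomaly, $r$, $v$ and $e^{\ii f}$ are analytic functions of these data near this set, also at $\Gamma=0$. The relation $s=I^{-3}t-f$ can be solved for $t$, because $df/dt=O(1/K)$. Cauchy's inequalities give the last assertion.
\end{proof}

From now on $\ell=(K+|s|)^{2/3}$. The section $\cA$ is given by $v=0$ with $r$ large. On it we use the coordinates $(\Lambda,\lambda,z)$ with $z=R_{\pm\pi}\zeta=-\zeta$. The Poincar\'e--Cartan form restricts to $\Lambda\,d\lambda+\vartheta_0(z)$, and $a=a(\Lambda)$ equals $a_2$ up to a factor $1+O(a^{-2})$. The return map $P$ sends a point of $\cA$ to the next local maximum of $r$. It is exact symplectic, and it is reversed by the involutions \eqref{rev}.

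\section{The Averaging Procedure}

\subsection{Elimination of the fast angle far from the binary}
Let $D$ be a large constant, $s_0=DK$ and $\rho=r^{-1/2}$. Let $\rho_0=C_0s_0^{-1/3}$, with $C_0$ so large that $|\rho|,|v|<\rho_0$ in Lemma \ref{kep} whenever $|s|\ge s_0/2$. The \emph{far zone} is
$$\mathcal F_j=\{|\rho|<j\rho_0,\ |v|<j\rho_0,\ |\Im\lambda|<j\sigma,\ \zeta\in Z_j\}.$$
It includes $r=\infty$. We use on it the coordinates $(\rho/\rho_0,v/\rho_0,\zeta)$. The next statement is Neishtadt's theorem \cite{N1}, with a weight.

\begin{prop}\label{avg}
There are $\gamma>0$, independent of $D$, and a real analytic, $\lambda$-periodic, exact symplectic change $u\mapsto\hat u=u+O(\rho^6)$ on $\mathcal F_8$, which transforms $\Lambda$ into $\hat I(\hat u)+\mathcal R(\hat u,\lambda)$ with
$$\hat I=I+O(\rho^6),\qquad\mathcal R=O(e^{-\gamma DK}\rho^6).$$
\end{prop}
\begin{proof}
For functions divisible by $\rho^6$, put $\|F\|=\sup|F/\rho^6|$. On $\mathcal F_{10}$ we have $\|W\|=O(1)$. The Poisson tensor is bounded, and the bracket of $\rho$ and $v$ is a multiple of $\rho^3$. By \eqref{ham}, both $X_I$ and $\rho^{-1}X_I\rho$ are $O(\rho_0^3)$. These bounds are independent of $D$. Lowering the index $j$ by $d$ therefore gives
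$$\|X_\chi I\|\le C\rho_0^3d^{-1}\|\chi\|,\qquad\|X_\chi F\|\le C\rho_0^6d^{-2}\|\chi\|\,\|F\|.$$
Suppose that $\Lambda_n=I+V_n+W_n$, with $V_n$ independent of $\lambda$; we start from $V_0=0$, $W_0=W$. Solve $\partial_\lambda\chi=W_n-\langle W_n\rangle$, where $\langle\cdot\rangle$ is the mean in $\lambda$, and let $\phi^t$ be the flow of $X_\chi$. Then $\phi^1$ transforms $\Lambda_n$ into $I+V_{n+1}+W_{n+1}$, where
$$V_{n+1}=V_n+\langle W_n\rangle,\qquad W_{n+1}=\int_0^1X_\chi\bigl(\Lambda_n-(1-t)\partial_\lambda\chi\bigr)\circ\phi^t\,dt .$$
Take $d=C'\rho_0^3$ with $C'$ large. The flow moves points by much less than $d$ and changes $|\rho|$ by a factor less than $2$. By induction, $\|W_{n+1}\|\le\frac12\|W_n\|$ and $\|V_n\|\le2\|W\|$. We make $\lfloor1/d\rfloor\asymp DK$ steps and stop on $\mathcal F_9$. At a fixed distance from its boundary, the $n$-th step moves points by $O(2^{-n}\rho^6)$.
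\end{proof}

We fix $D$ with $\gamma D\ge11\Theta$, and so large that $3K$ is small compared with $\epsilon_0s_0$. Put $\ee=e^{-10\Theta K}$. Along solutions in the far zone,
\begin{equation}\label{adiab}
d\hat I/d\lambda=O(\ee\,r^{-3}),\qquad I(u)=\hat I(\hat u)+O(r^{-3}).
\end{equation}

\subsection{Averaged elements}\label{sec:el}
Consider the two boxes
$$\mathcal B^\pm=\{|s\mp s_0|<3K,\ |I-1|<K^{-0.68},\ z\in Z_7\}.$$
By Lemma \ref{kep}, in the coordinates $(s,I,z)$ we have there
$$X_{\hat I}=\partial_s+\bigl(O(K^{-4/3}),O(K^{-3}),O(K^{-2})\bigr).$$
Given $(u,\lambda)$ with $u\in\mathcal B^\pm$, move $\hat u$ along $X_{\hat I}$ for the complex time $p$ needed to reach $s=\pm s_0$. The \emph{averaged elements} of $(u,\lambda)$ are $\hat I(\hat u)$, the angle $\lambda+p\mp s_0$, and the value of $z$ at the point reached. We denote them by $(I,\varphi,z)$ again. They have three properties.
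\begin{enumerate}
\item[(a)] They differ from the osculating elements by $O(K^{-2})$, $O(K^{-1/3})$, $O(K^{-1})$. Together with $\lambda$ they form a system of coordinates.
\item[(b)] They are constant for the flow of $\hat I$. So along true solutions in the box they vary by $O(\ee)$ over a time $O(K)$.
\item[(c)] The Poincar\'e--Cartan form is $I\,d\varphi+\vartheta_0(z)+\mathcal R\,d\lambda$, up to the differential of a $\lambda$-periodic function.
\end{enumerate}
Let $\Sigma^\pm$ be the sections $p=0$. On them we add $\mathcal R=O(\ee)$ to $I$, so that $(I,\varphi,z)$ become exactly symplectic coordinates.

\subsection{The three legs of a revolution}
\begin{lem}\label{drift}
Let $I_*$ be as in Lemma \ref{kep}. Consider a solution along a horizontal segment in $|\Im\lambda|<7\sigma$ which starts with $\Im s=O(1)$ and $z=z_0\in Z_6$. Suppose that $|\Re s|\le\Phi(I_*)/2+O(1)$ and $I-I_*=O(\ell^{-5/2})$ along it. Then the osculating elements change by
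\begin{align*}
\Delta\varphi&=-\int\partial_I\langle W\rangle(s,I_*,z_0)\,ds+O(K^{-4/3})=O(K^{-1/3}),\\
\Delta z&=\int X_{\langle W\rangle}(s,I_*,z_0)\,ds+O(K^{-2})=O(K^{-1}),
\end{align*}
where the integrals are taken over the range of $\Re s$.
\end{lem}
\begin{proof}
By \eqref{osc}, $\varphi$ and $z$ have velocities $O(\ell^{-2})$ and $O(\ell^{-3})$. Their integrals are $O(K^{-1/3})$ and $O(K^{-1})$, so the solution stays in the domain of Lemma \ref{kep}. Now freeze $I$ at $I_*$ and $z$ at $z_0$, and replace $s$ by $\Re\lambda$ plus a real constant. This changes the two velocities by $O(\ell^{-7/2}+\ell^{-2}/K)$ and $O(\ell^{-9/2}+\ell^{-3}/K)$. Finally, integrate by parts the terms with zero mean in $\lambda$, which gains a factor $\ell^{-3/2}$.
\end{proof}

We write $P=T_+\circ S\circ T_-$, where $T_-:\cA\to\Sigma^-$, $S:\Sigma^-\to\Sigma^+$ and $T_+:\Sigma^+\to\cA$ are the Poincar\'e maps. When convenient, we write $(I,\varphi)$ for $(\Lambda,\lambda)$ on $\cA$.

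\begin{prop}\label{legs}
\begin{enumerate}
\item The map $S:(I,\varphi,z)\mapsto(I',\varphi',z')$ is holomorphic for $|I-1|<K^{-2}$, $|\Im\varphi|<5\sigma$, $z\in Z_5$. There $\varphi'=\varphi+O(K^{-1/3})$ and $z'=z+O(K^{-1})$.
\item Let $a=a(I_*)\in[e^{K/\Theta},e^{\Theta K}]$. The maps $T_\pm$ are holomorphic for $|I-I_*|<\sigma/|2\Phi'(I_*)|$, $|\Im\varphi|<3\sigma$, $z\in Z_3$. Both have the form
$$(I,\varphi,z)\mapsto\bigl(I+O(a^{-3}),\ \varphi+\tfrac12\Phi(I)+O(K^{-1/3}),\ z+O(K^{-1})\bigr).$$
\item A real orbit which crosses $\Sigma^+$ with $1-K^{-2}<I<1-e^{-\Theta K}$ and $z\in Z_3$ escapes: $r$ increases from then on, at least linearly in time.
\end{enumerate}
\end{prop}
\begin{proof}
On the central leg, $dI/d\lambda=O(\ell^{-9/2})$ gives $I-1=O(K^{-2})$. On the two other legs, \eqref{adiab} gives $I-I_*=O(a^{-5/2}+\ell^{-3})$. So Lemma \ref{drift} applies on each leg. The target section is reached after a bounded complex adjustment of $\lambda$, since $ds/d\lambda=1+o(1)$. At an apocentre the osculating elements satisfy $\Lambda=I+O(a^{-3})$ and $\lambda=\varphi\pm\Phi(I)/2$, and $\Phi(I)=\Phi(\Lambda)+O(a^{-1/2})$. This proves (1) and (2).

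In (3), as long as the orbit is in the far zone, \eqref{adiab} and \eqref{ham} give $v^2\ge M/r+C^{-1}e^{-\Theta K}$. Hence $\int r^{-3}dt=O(1/K)$, and $\zeta$ changes by $O(1/K)$ up to a rotation. So the orbit never leaves the far zone.
\end{proof}

\section{The Exchange of Energy}\label{sec:kick}

\begin{prop}\label{upper}
There are holomorphic functions $w_\pm(I,z)$, complex conjugate to each other on the real domain, such that for every $\delta>0$, on the domain of $S$,
$$I'=I+w_+e^{\ii\varphi}+w_-e^{-\ii\varphi}+O(e^{-(2-\delta)K}),\qquad w_\pm=O(e^{-(1-\delta)K}).$$
\end{prop}
\begin{proof}
\emph{Step 1: continuation to a wide strip.} Put $y_0=(1-\delta)K$ and consider
$$|I-1|<K^{-3/2},\qquad|\Re\varphi|<10\pi,\qquad|\Im\varphi|<y_0+2,\qquad z\in Z_6 .$$
Take the point of $\mathcal B^-$ which has these averaged elements at time $\lambda=-s_0$. We continue its solution up to $\lambda=s_0$.

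The parabola with $\Gamma=c$ is given by
\begin{equation}\label{barker}
r_0=q(1+\tau^2),\qquad t=\tfrac32K\bigl(\tau+\tfrac13\tau^3\bigr),\qquad e^{\ii f_0}=\frac{1+\ii\tau}{1-\ii\tau}.
\end{equation}
It is holomorphic for $|\Im t|<K$. We use the contour $\lambda=p-f_0(p-\varphi)$, $p\in[-s_0,s_0]$. Its ends are joined to $\mp s_0$ by segments of bounded length, on which $|\Im\lambda|<\sigma$ because $D$ is large. Put $\tilde z=R_{f_0}\zeta$. Then $(\lambda,\zeta)=R_{-f_0}(p,\tilde z)$ with $p$ real and $f_0$ bounded. So $x$ is holomorphic and bounded along the contour as long as $\tilde z\in Z_{12}$.

Write the equations in the variables $(r/q,\,v\sqrt q,\,\tilde z)$, with time $p/K$. Up to $O(K^{-1/3})$ they are Kepler's radial equations with $\Gamma=c$, together with a rotation of $\tilde z$ at the speed $K(f_0'-c/r^2)$. This limiting system has the solution $r=r_0(p-\varphi)$, $\tilde z=z$, which stays at a fixed distance from its singularities. Our initial point is within $O(K^{-1/3})$ of that solution, and by Gronwall's lemma it remains so. In particular it arrives in $\mathcal B^+$.

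Let $\tilde S(I,\varphi,z)$ be the averaged elements on arrival. The map $\tilde S$ is holomorphic, and $\tilde S-\mathrm{id}=O(K)$. By property (b), $\tilde S=S+O(K^3\ee)$ where both are defined.

\emph{Step 2: approximate periodicity.} Replacing $\varphi$ by $\varphi+2\pi$ amounts to replacing the time interval by $[-s_0-2\pi,s_0-2\pi]$. By (b) and Cauchy's inequalities, each component $F$ of $\tilde S-\mathrm{id}$ therefore satisfies, on a slightly smaller domain,
\begin{equation}\label{per}
F(\varphi+2\pi)-F(\varphi)=O(K^3\ee).
\end{equation}
Put $F_n=\frac1{2\pi}\int_0^{2\pi}Fe^{-\ii n\varphi}d\varphi$. Moving this segment to $\Im\varphi=\mp y_0$ gives $F_{\pm1}=O(Ke^{-y_0})$. For $|\Re\varphi|<4\pi$ and $\Im\varphi$ bounded, we write
$$F(\varphi)=\frac1{2\pi}\oint\frac{F(\varphi_1)\,d\varphi_1}{1-e^{\ii(\varphi-\varphi_1)}},$$
integrating around the rectangle $|\Re(\varphi_1-\varphi)|\le\pi$, $|\Im\varphi_1|\le y_0$. On the vertical sides the kernel is bounded by $1$, and the two contributions cancel up to $O(K^4\ee)$. The kernel is $1+e^{\ii(\varphi-\varphi_1)}+O(e^{-2y_0})$ on the lower side and $-e^{\ii(\varphi_1-\varphi)}+O(e^{-2y_0})$ on the upper side. Hence
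\begin{equation}\label{four}
F=F_0+F_1e^{\ii\varphi}+F_{-1}e^{-\ii\varphi}+O(Ke^{-2y_0}).
\end{equation}
We define $w_\pm=F_{\pm1}$ for the component $F=I'-I$. These functions do not depend on $\delta$.

\emph{Step 3: the mean of $I'-I$.} Fix $I$ and $z$, and consider the arc $0\le\varphi\le2\pi$ at time $-s_0$. Follow the flow from its end for a time $2\pi$. Modulo $2\pi$ in $\lambda$, this returns to within $O(\ee)$ of its beginning, and we close the loop by a short segment. The integral of the Poincar\'e--Cartan form over this loop equals its integral over the image of the loop after the time $2s_0$. By (b) and (c),
$$\int_0^{2\pi}\bigl(I'\,\partial_\varphi\varphi'+\vartheta_0(\partial_\varphi z')\bigr)d\varphi=2\pi I+O(K^5\ee).$$
By \eqref{four}, each of $I'-I$, $\varphi'-\varphi$ and $z'$ is a constant plus a function with zero mean which is $O(Ke^{-y_0})$ in $C^1$. In the integral, the terms linear in these functions are negligible by \eqref{per}. So the mean of $I'-I$ is $O(K^2e^{-2y_0})$. Since $\delta$ is arbitrary, the proposition follows.
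\end{proof}

The following lower bound is proved in Appendix \ref{app:low}.

\begin{prop}\label{lower}
For all masses and all large $K$, $\ \sup_{Z_1}|w_+(1,\cdot)|\ge K^{-2}e^{-K}$.
\end{prop}

Thus $e^Kw_+(1,\cdot)$ satisfies the hypotheses of Lemma \ref{holo} in Appendix \ref{app:holo}. A diagonal argument gives the order of the energy exchange for most binaries.

\begin{cor}\label{kick}
There are sets $\mathcal G_K\subset\cZ_0$, with $\operatorname{vol}(\cZ_0\setminus\mathcal G_K)\to0$, and numbers $B_K\to\infty$, such that uniformly for $z\in\mathcal G_K$
$$\varepsilon(z):=2|w_+(1,z)|=e^{-(1+o(1))K},$$
and $w_+(1,z_1)=(1+o(1))\,w_+(1,z)$ for all complex $z_1$ with $|z_1-z|\le B_K/K$.
\end{cor}

\section{The Quadrupolar Dynamics}\label{sec:quad}

In this section $G,H,g,h,e$ are the functions of $z\in\cZ$ obtained by setting $\Lambda=1$, and $\cos i=H/G$. The quadrupolar Hamiltonian \cite{LZ} becomes, for $c=\infty$,
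$$\cL=H^2+k,\qquad k=e^2(2-5\sin^2i\,\sin^2g)=(1-G^2)\Bigl(2-5\Bigl(1-\frac{H^2}{G^2}\Bigr)\sin^2g\Bigr).$$

\subsection{Action-angle coordinates}
Fix $H$ with $0<|H|<1$. Where $k>0$, it decreases strictly with $G$. So each level $0<k<2(1-H^2)$ is a curve along which $g$ circulates. Negative values of $k$ occur for $H^2<3/5$. On the lines $g=\pm\pi/2$, $k$ is strictly convex in $G^2$, and each negative level above the minimum consists of one oval around each of these lines. Taking the sign of $H$ into account, we get six connected families of regular invariant two-tori. Their union $\cZ'$ is open and has full measure in $\cZ$.

On each family we use the actions $Y_1=\frac1{2\pi}\oint G\,dg$ and $Y_2=H$. As the origin of the angles $y$ we take $\{g=h=0\}$ in the circulating case, and a component of $\{g=\pm\pi/2,\,h=\pi/2\}$ in the librating case. These sections are Lagrangian, and they are fixed respectively by the first and the second involution \eqref{rev}. That involution therefore reads $(Y,y)\mapsto(Y,-y)$. The rotations $R_\alpha$ translate $y_2$. Let $\omega(Y)$ be the frequency vector of $X_\cL$; its first component does not vanish.

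\begin{lem}\label{nondeg}
On each family, $\det\partial_Y\omega\ne0$ outside a closed set of measure zero.
\end{lem}
\begin{proof}
Regard $Y_1$ as a function $\mathcal Y(k,H)$. Implicit differentiation gives
$$\det\partial_Y^2\cL=\mathcal Y_k^{-4}\bigl(\mathcal Y_{kk}(\mathcal Y_{HH}-2\mathcal Y_k)-\mathcal Y_{kH}^2\bigr).$$
Near $e=0$ we have $k=2(e\cos g)^2+(5H^2-3)(e\sin g)^2+O(e^4)$. For $0<H^2<3/5$ this is a nondegenerate saddle, and it is the only critical point on the level $k=0$. Each family is adjacent to this separatrix. There $\mathcal Y=\mathcal Y^1k\log|k|+\mathcal Y^2$, with $\mathcal Y^1,\mathcal Y^2$ analytic in $(k,H)$ and $\mathcal Y^1\ne0$. As $k\to0$, the bracket is therefore equivalent to $-2(\mathcal Y^1)^2k^{-1}\log|k|$. So the determinant is an analytic function which does not vanish identically.
\end{proof}

\subsection{The return map below the threshold}
\begin{prop}\label{ret}
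Let $\theta<2/5$, $a=a(I_*)\asymp A$ and $\kappa=\pi m_2/(4MK)$. For $\Lambda-I_*=o(a^{-5/2})$, $|\Im\lambda|<\sigma$ and $z\in Z_1$, the map $P$ is holomorphic, and for some $\delta>0$ it has the form
\begin{align*}
\Lambda&\mapsto\Lambda+O(a^{-5/2}e^{-\delta K}),\\
\lambda&\mapsto\lambda+\Phi(\Lambda)+\kappa\psi(z)+o(\kappa),\\
z&\mapsto z+\kappa X_\cL(z)+o(\kappa).
\end{align*}
The analytic function $\psi$ is independent of $K$ and invariant under \eqref{rev}. It is a trigonometric polynomial of degree at most $3$ in $y_2$.
\end{prop}
\begin{proof}
By Propositions \ref{legs} and \ref{upper}, $\Lambda$ changes by $O(a^{-3}+e^{-(1-\delta')K})$ for every $\delta'>0$. Since $5\theta/2<1$, this gives the first line. It also shows that $I-I_*=O(\ell^{-5/2})$ during the whole revolution, so Lemma \ref{drift} applies from apocentre to apocentre.

The remainder $O(r^{-6})$ in \eqref{W} contributes $o(\kappa)$, and $ds=(I^{-3}-\Gamma/r^2)\,dt$. The boundary term which comes from the dependence of the period on $I$ is $O(\Phi'a^{-3})=o(\kappa)$. Hence $\Delta\varphi=-\partial_I\cW+o(\kappa)$ and $\Delta z=X_\cW+o(\kappa)$, where $\cW(I,z)=m_2\oint\langle U\rangle dt$ is taken over one Keplerian revolution.

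Let $e_2=(1+2E\Gamma^2/M^2)^{1/2}$. Substituting $dt=r^2df/\Gamma$ and $1/r=M(1+e_2\cos f)/\Gamma^2$, we obtain
$$\cW=\sum_{n\ge2}\frac{M^{n-1}}{\Gamma^{2n-1}}\cW_n,\qquad \cW_n=m_2\bigl(m_0^{n-1}+(-1)^nm_1^{n-1}\bigr)\int_0^{2\pi}\bigl\langle|x|^nP_n\bigr\rangle(1+e_2\cos f)^{n-1}df .$$
Here $\cW_n=O(C^n)$ for $|e_2|\le2$, and $\partial_Ie_2\sim-\beta c^2/M^2$. By parity, $\cW_2$ does not depend on $e_2$. At $I=1$ and $c=\infty$, the averages $\langle|x|^2\rangle=1+\frac32e^2$ and $\langle x_3^2\rangle=\frac12\sin^2i\,(1-e^2+5e^2\sin^2g)$ give
$$\cW_2=\tfrac\pi2m_2\langle|x|^2-3x_3^2\rangle=\tfrac\pi4m_2(3\cL-1).$$
Therefore $\kappa^{-1}\cW\to\cL-\frac13$. In $\kappa^{-1}\partial_I\cW$, the terms $n=2$ and $n=3$ have finite limits, and the other terms sum to $O(c^{-2})$. We put $\psi=-\lim\kappa^{-1}\partial_I\cW$. It has the stated symmetry and degree because $\cW_2$ and $\cW_3$ do.
\end{proof}

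\section{The KAM Theorem and the Quasi-periodic Motions}

We use the KAM theorem for reversible maps \cite[Theorem 1.1]{Sev}; see also \cite{BHS}.

\begin{theo}\label{kam}
Let $B\subset\R^n$ be a closed ball and $\mathcal N$ a complex neighborhood of $\T^n\times B$. For every $\delta>0$ there is $\delta'>0$ with the following property. Let a real analytic map be reversed by $(\phi,p)\mapsto(-\phi,p)$, and $\delta'$-close on $\mathcal N$ to $(\phi,p)\mapsto(\phi+p,p)$. Then it has analytic invariant tori, $\delta$-close in $C^1$ to tori $p=\mathrm{const}$, on which it is analytically conjugate to Diophantine translations, and which fill $\T^n\times B$ up to a set of measure less than $\delta$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $N=\lfloor1/\kappa\rfloor$. Divide the range of $\Lambda$ into cells on which $J=N\Phi(\Lambda)-2\pi j$ runs over $[0,2\pi]$, for some integer $j$. On each cell $d\Lambda/dJ$ is constant up to a factor $1+o(1)$. The two incomplete cells at the ends are negligible.

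By Proposition \ref{ret}, $N$ iterations of $P$ change $J$ by $O(N^2e^{-\delta K})$. In the variable $z$ they form an Euler scheme for the flow $z(t)$ of $X_\cL$. Hence, on a complex neighborhood of $\T\times[0,2\pi]\times\cZ_0$ independent of $K$, and uniformly in $j$, the map $P^N$ converges to
$$(\lambda,J,z)\mapsto\Bigl(\lambda+J+\int_0^1\psi(z(t))\,dt,\ J,\ z(1)\Bigr),$$
as long as the quadrupolar orbit of $z$ stays in $\cZ_0$. We therefore restrict to the quadrupolar tori contained in the interior of $\cZ_0$. They exhaust $\cZ'$ as $\cZ_0$ grows.

Remove the actions $Y$ at which $\det\partial_Y\omega=0$, or at which $n_1\omega_1+n_2\omega_2=0$ for some nonzero integer vector with $|n_2|\le3$. Since $\omega_1\neq0$, locally only finitely many such relations can hold. By Lemma \ref{nondeg} we have removed a closed set of measure zero. Near each remaining value of $Y$ we solve
$$\psi=\psi_0(Y)+\omega\cdot\partial_y\chi .$$
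There are no small divisors, so $\chi$ is analytic. It can be taken odd in $y$, because $\psi$ is even. In the coordinates
$$\phi=(\lambda-\chi,\,y),\qquad p=(J+\psi_0(Y),\,\omega(Y)),$$
the limit map is $(\phi,p)\mapsto(\phi+p,p)$, and $P^N$ is reversed by $(\phi,p)\mapsto(-\phi,p)$. We cover all but a small part of the action space by finitely many balls, independent of $K$ and $j$, and apply Theorem \ref{kam} on each. We obtain $P^N$-invariant tori which fill a proportion arbitrarily close to $1$. They are graphs over $(\lambda,y)$ with small slope in $(J,Y)$.

Let $\cT$ be one of these tori. The restriction of the symplectic form to $\cT$ is exact and invariant under a minimal translation. So it vanishes, and $\cT$ is Lagrangian. In the coordinates $(\lambda,J,z)$ the map $P$ is $C^1$-close to a translation of $\lambda$, so $P(\cT)$ is a Lagrangian graph too. As $P$ is exact, $\cT$ and $P(\cT)$ are the graphs of two cohomologous closed forms on $\T^3$. They therefore intersect. Both are minimal for $P^N$, so they coincide, and $\cT$ is a primary torus.

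On $\cT$, the map $P$ commutes with a minimal translation, so it is a translation. It is Diophantine because its $N$-th power is. Hence the analytic return time is cohomologous to a constant, and the reduced flow on the four-torus swept out by $\cT$ is analytically conjugate to a linear flow. On this torus $e$ stays away from $1$, and $r$ is bounded and at least of order $q$. Restoring the rotation about the angular momentum adds one frequency.
\end{proof}

\section{Beyond the Threshold}

In this section $\theta>2/5$. Fix the initial values of $\Lambda$ and of $z=z_0\in\mathcal G_K$, and let $\lambda$ be uniformly distributed. Write $2w_+(1,z_0)=-\ii\varepsilon e^{\ii\varphi_0}$, with $\varepsilon=\varepsilon(z_0)$. By Proposition \ref{upper} and Corollary \ref{kick},
\begin{equation}\label{sine}
I'=I+\varepsilon\bigl(\sin(\varphi+\varphi_0)+o(1)\bigr)
\end{equation}
on the complex domain $|I-1|\le e^{-K/3}$, $|\Im\varphi|<5\sigma$, $|z-z_0|\le B_K/K$. Indeed, $w_\pm(I,z)-w_\pm(1,z)=o(\varepsilon)$ there by Cauchy's inequality. So at real points with $z-z_0=O(1/K)$ we have
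\begin{equation}\label{der}
\partial_\varphi I'=\varepsilon\bigl(\cos(\varphi+\varphi_0)+o(1)\bigr),\qquad\partial_zI'=o(K\varepsilon),\qquad\partial_II'=1+o(1).
\end{equation}
During a bounded number of revolutions, $z$ stays within $O(1/K)$ of $z_0$, and $a\ge C^{-1}\min(A,1/\varepsilon)$. Since $\theta>2/5$, it follows that
\begin{equation}\label{strong}
|\Phi'|\,\varepsilon\to\infty,\qquad a^{-3}=o(\varepsilon).
\end{equation}

\subsection{The random walk}
\begin{theo}\label{walk}
Fix $N$. One can couple $\lambda$ with independent uniform angles $\Omega_1,\dots,\Omega_N$ so that the following holds with probability $1-o(1)$, uniformly in $\Lambda$ and $z_0$. Let $n_*$ be the first $n$ such that
$$\Lambda-1+\varepsilon(\sin\Omega_1+\dots+\sin\Omega_n)<0 .$$
For each $n\le\min(N,n_*)$, the orbit crosses $\Sigma^-$ an $n$-th time, with $\varphi+\varphi_0=\Omega_n+o(1)$, and during this passage $I$ changes by $\varepsilon(\sin\Omega_n+o(1))$. If $n_*\le N$, the third body escapes after the $n_*$-th passage.
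\end{theo}
\begin{proof}
We iterate curves, as is done for the standard map in \cite{BDZ}. Call an arc in $\Sigma^-$ \emph{admissible} if $\varphi$ runs along it over an interval of length $2\pi$, and
$$z-z_0=O(1/K),\qquad dI/d\varphi=o(\varepsilon),\qquad dz/d\varphi=O(1/K).$$
By Proposition \ref{legs} and \eqref{strong}, $T_-$ maps the initial circle to an admissible arc. The distribution of $\varphi$ on it has a density which is constant up to a factor $1+o(1)$.

Along an admissible arc, \eqref{der} and Cauchy's inequalities give
$$dI'/d\varphi=\varepsilon\bigl(\cos(\varphi+\varphi_0)+o(1)\bigr),\qquad d\varphi'/d\varphi=1+o(1),\qquad dz'/d\varphi=O(1/K).$$
Fix $\delta>0$ and discard the points where $|\cos(\varphi+\varphi_0)|<\delta$ or $|I'-1|<\delta\varepsilon$. They have measure $O(\sqrt\delta)$. The points with $I'-1\le-\delta\varepsilon$ escape, by Proposition \ref{legs}(3). The remaining points have $a(I')\le e^{\Theta K}$, so they return to $\Sigma^-$, with coordinates $(I'',\varphi'',z'')$. We apply Cauchy's inequalities to Proposition \ref{legs}(2), whose domain has radius $\asymp1/|\Phi'|$ in $I$. Together with \eqref{strong}, this gives
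$$\frac{d\varphi''}{d\varphi}=(1+o(1))\,\Phi'(I')\,\varepsilon\cos(\varphi+\varphi_0),\qquad\frac{dI''}{d\varphi}=O(\varepsilon),\qquad\frac{dz''}{d\varphi}=O\Bigl(\frac{|\Phi'|\varepsilon}K\Bigr).$$
The first derivative tends to infinity. So, up to measure $o(1)$, the returning part splits into intervals of length $o(1)$, each of which is mapped onto an admissible arc. On each such interval $I'$ varies by $o(\varepsilon)$, and hence $d\varphi''/d\varphi$ is constant up to a factor $1+o(1)$.

Thus, conditionally on an interval which determines all previous phases up to $o(1)$, the next phase is uniform up to $o(1)$ in total variation. We iterate $N$ times, use \eqref{sine}, and let $\delta\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3) and (4)]
We have $(\Lambda-1)/\varepsilon\asymp1/(A\varepsilon)$. If $\theta<1$, this tends to infinity and no escape occurs in $N$ revolutions. At the apocentres $E=\frac\beta2(\Lambda^{-2}-1)+O(a^{-3})$, so (3) follows from Theorem \ref{walk}. If $\theta>1$, the ratio tends to $0$. The probability of returning after each of the first $n$ passages then tends to the probability that the first $n$ partial sums of the $\sin\Omega_j$ are positive. By Sparre Andersen's theorem for symmetric continuous laws \cite[Chapter XII]{Fe}, this probability is $\binom{2n}n4^{-n}$.
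\end{proof}

\subsection{Non-existence of primary tori}
The following argument is a version of the conjugate point criterion of converse KAM theory \cite{MMS}. We use the symplectic coordinates $(I,Y;\varphi,y)$ and call the plane $d\varphi=dy=0$ \emph{vertical}. Given a path of symplectic matrices starting at the identity, the \emph{index} of a Lagrangian plane is the algebraic number of times at which its image meets the vertical nontrivially. It is defined when both ends are transversal to the vertical, and it is locally constant. The indices of two planes along the same path differ by at most $3$ \cite{A}.

Let $\mathrm{Sh}(\nu)$ be the linear map which adds $\nu\,dI$ to $d\varphi$.

\begin{lem}\label{fact}
At real points of the domains of Proposition \ref{legs}, with $z$ in a compact subset of $\cZ'$, the derivative of each of $T_-$, $S$, $T_+$ can be written $\mathrm{Sh}(\nu)L$. Here $\nu$ and $L$ depend continuously on the point, and $L=\mathrm{Id}+o(1)$ is symplectic. Put $\gamma=L_{I\varphi}$ and $\gamma'=L_{Iz}$. Then $L_{z\varphi}=O(|\gamma|+|\gamma'|)$, and:
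\begin{itemize}
\item for $T_\pm$, $\ \nu\sim\Phi'/2$ and $\gamma,\gamma'=O(a^{-3})$;
\item for $S$, $\ \nu=O(K^2)$, $\gamma=\partial_\varphi I'$ and $\gamma,\gamma'=O(e^{-0.9K})$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\mathsf M$ be the derivative, $\nu=\mathsf M_{\varphi I}/\mathsf M_{II}$ and $L=\mathrm{Sh}(-\nu)\mathsf M$. Cauchy's inequalities in Propositions \ref{legs} and \ref{upper} give the bounds on $\nu$, $\gamma$ and $\gamma'$. In particular $\nu\gamma$ and $\nu\gamma'$ are $o(1)$. They also show that $L-\mathrm{Id}=o(1)$, except possibly for the entries $L_{zI}$. The $I$-column and the $\varphi$-column of $L$ are symplectically orthogonal to its $z$-columns. This gives $L_{zI}=o(1)$ and the bound on $L_{z\varphi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
We join the identity to each $\mathrm{Sh}(\nu)L$ by the short path to $L$, followed by $\mathrm{Sh}(t\nu)L$, $0\le t\le1$. Concatenating the three paths gives a path from the identity to $DP$.

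Let $\cT$ be a primary torus in the given region. The path is defined at every point of $\cT$; for the last leg, apply Proposition \ref{legs} backwards from the end point. It depends continuously on the point. The tangent planes of $\cT$ are transversal to the vertical, so their index is a constant integer $m$. Along $N$ revolutions their index is $mN$.

We compare with a second plane, along an orbit which makes $N$ revolutions as in Theorem \ref{walk}, with $|\cos\Omega_n|\ge\delta$ for all $n\le N$. Write a plane transversal to the vertical as
$$dI=\alpha\,d\varphi+b\cdot dy,\qquad dY=b\,d\varphi+B\,dy .$$
Call it \emph{tame} if $\alpha,b,B$ are $o(1)$ and $|b|^2=o(|\alpha|)$. A tame plane does not meet the vertical during the short path to $L$. By Lemma \ref{fact}, its image under $L$ has
$$\tilde\alpha=\alpha+\gamma+o(|\alpha|+|\gamma|)+O(|b|^2+|\gamma'|^2),\qquad\tilde b=O(|\alpha|+|b|+|\gamma|+|\gamma'|).$$
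During the shear it meets the vertical once if $1+\nu\alpha<0$, and never if $1+\nu\alpha>0$. It becomes
$$\Bigl(\frac{\alpha}{1+\nu\alpha},\ \frac b{1+\nu\alpha},\ B-\frac{\nu\,bb^{T}}{1+\nu\alpha}\Bigr),$$
which is tame if $|1+\nu\alpha|\ge1/2$.

Start on $\cA$ with a tame plane for which $\alpha\sim2/\Phi'$. By \eqref{der} and \eqref{strong}, the three legs of the $n$-th revolution act as follows, and each leaves the plane tame.
\begin{itemize}
\item For $T_-$ we have $\gamma,\gamma'=o(\alpha)$ and $1+\nu\alpha\sim2$. There is no crossing, and afterwards $\alpha\sim1/\Phi'=o(\varepsilon)$.
\item For $S$, the matrix $L$ makes $\alpha\sim\varepsilon\cos\Omega_n$. Then $\nu\alpha=o(1)$, so there is no crossing.
\item For $T_+$ we have $\gamma,\gamma'=o(\alpha)$ and $|\nu\alpha|\to\infty$. Since $\nu<0$, there is a crossing exactly when $\cos\Omega_n>0$. Afterwards $\alpha\sim2/\Phi'$ again.
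\end{itemize}
All crossings have the same sign, because the crossing form is $\nu\,dI^2$. So, up to sign, the index of this plane is the number $N_+$ of those $n\le N$ with $\cos\Omega_n>0$.

If the orbit lies on $\cT$, then $N_+$ is within $3$ of a multiple of $N$. Hence $N_+\le3$ or $N_+\ge N-3$. An orbit on $\cT$ does not escape. By Theorem \ref{walk}, the probability in question is therefore at most
$$2^{1-N}\sum_{j\le3}\binom Nj+O(N\delta)+o(1).$$
Let $K\to\infty$, then $\delta\to0$, then $N\to\infty$.
\end{proof}

\appendix

\section{The Passage near the Complex Collision}\label{app:low}

We prove Proposition \ref{lower}. Put $\zeta^\pm=\xi\mp\ii\eta\in\mathbb C^2$, and define $z^\pm$ from $z$ in the same way. We shall compute the first harmonic of the component $z_1^-$ of $\tilde S$ at $(I,z)=(1,0)$.

\subsection{The reference solution}
Put $\Gamma_0=c-\beta$, $q_0=\Gamma_0^2/(2M)$ and $K_0=\Gamma_0^3/(3M^2)<K$. Let $r_0,t,f$ be the functions of $\tau$ given by \eqref{barker} with $q_0,K_0$ in place of $q,K$, and let $s(\tau)=t-f$. The function $\tau(t)$ is holomorphic in the plane slit along $\pm\ii[K_0,\infty)$, and
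$$t-\ii K_0=\tfrac12K_0(\tau-\ii)^2(\tau+2\ii).$$
So for $\Im t\ge0$ and $t=O(K)$, both $|e^{\ii f}|$ and $|r_0|/q_0$ are comparable to $(|t-\ii K_0|/K)^{1/2}$. Consider
$$\mathcal S=\{|s|\le2DK,\ \ K/5\le\Im s\le K_0-0.54\log K+|\Re s|\}.$$
For $s\in\mathcal S$ and a suitable constant $C$, the map $t\mapsto s+f(t)$ is a contraction of the rectangle
$$s+\{|\Re|\le C,\ -C\le\Im\le\tfrac12\log K+C\}.$$
Indeed, this rectangle is at distance at least $0.02\log K$ from the slit, and $df/dt=\Gamma_0/r_0^2=O(1/\log K)$ on it. Thus $\tau$ is a holomorphic function of $s\in\mathcal S$. With $d=|s-\ii K_0|$, we have
\begin{equation}\label{sizes}
|r_0|\asymp K^{1/6}d^{1/2},\qquad|e^{\ii f}|\asymp(d/K)^{1/2},\qquad\frac{df}{ds},\ \frac{d\log r_0}{ds},\ \frac{d\tau}{ds}=O(1/d).
\end{equation}

Put $y_*=K_0-\frac34\log K$. Consider initial averaged elements, at $\lambda=-s_0$, with
\begin{equation}\label{dom}
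|I-1|\le K^{-2},\qquad|z|\le K^{-1},\qquad|\Re\varphi|<10\pi,\qquad K/2\le-\Im\varphi\le y_*+1 .
\end{equation}
We follow the solution along the \emph{real} segment $-s_0\le\lambda\le s_0$. An asterisk denotes the value of a reference function at $s_*=\lambda-\varphi$, and $d=|s_*-\ii K_0|$. Then $d\asymp|\lambda-\Re\varphi|+d_{\min}$, with $d_{\min}\ge\frac12\log K$.

\subsection{The equations}
For the true solution put $\tau=rv/\Gamma$. Define $\tilde f$ by $d\tilde f/dt=\Gamma/r^2$, with $\tilde f=f_*$ at $\lambda=-s_0$, and put $\tilde z^\pm=e^{\pm\ii\tilde f}\zeta^\pm$. Let $\partial_R$ be the generator of the rotations $R_\alpha$. From \eqref{ham} we obtain
\begin{equation}\label{eqs}
\frac{d\tilde z^\pm}{dt}=\pm2\ii m_2e^{\pm\ii\tilde f}\frac{\partial U}{\partial\zeta^\mp},\qquad\frac{dE}{dt}=\beta m_2\frac\Gamma{r^2}\bigl(\tau\,r\partial_rU-\partial_RU\bigr).
\end{equation}
While $\zeta$ is small, we also have
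\begin{gather*}
\Gamma^2(1+\tau^2)=2Mr+2Er^2,\qquad \frac{d(rv)}{dt}=\frac Mr+2E+O(r^{-3}),\qquad\frac{d\Gamma}{dt}=O(r^{-3}),\\
\frac{d\lambda}{dt}=\Lambda^{-3}-\frac\Gamma{r^2}+O(r^{-3}),\qquad\Lambda-1=O(|E|+|r|^{-3}),\qquad\Gamma-\Gamma_0=-\beta\bigl(\Lambda-1-\tfrac12\tilde z^+\!\cdot\tilde z^-\bigr).
\end{gather*}
Consequently
\begin{equation}\label{phase}
\frac{r}{r_0(\tau)}-1\quad\text{and}\quad\frac{ds(\tau)}{d\lambda}-1\quad\text{are}\quad O\Bigl(|Er|+|r|^{-2}+\frac{|\Gamma-\Gamma_0|}c\Bigr).
\end{equation}

\subsection{A priori estimates}
Let $\chi=1$ for $\lambda>\Re\varphi$ and $\chi=0$ otherwise. We claim that, for a large constant $C_1$, the solution exists on the whole segment and satisfies
\begin{equation}\label{boot}
\begin{gathered}
|E|\le C_1|r_*|^{-3}+K^{-0.69}\chi,\qquad|\tilde z^+|\le K^{-0.99},\qquad|\tilde z^-|\le(\log K)^{-1/2},\\
|s(\tau)-s_*|\le d/\log K,\qquad|\tilde f-f_*|\le1 .
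\end{gathered}
\end{equation}
By property (a) of Section \ref{sec:el}, at $\lambda=-s_0$ we have $E=O(K^{-2})$, $\tilde z^\pm=O(1/K)$ and $s(\tau)-s_*=O(K^{-1/3})$. We assume \eqref{boot} up to some time and improve each inequality.

Under \eqref{boot}, $s(\tau)\in\mathcal S$, $|r|\asymp|r_*|$, and
$$\zeta=O\bigl(K^{-0.49}+(d/K)^{1/2}(\log K)^{-1/2}\bigr).$$
The bound in \eqref{phase} is $O(K^{-1/3}d^{-1}+K^{-1.32}+K^{-0.69}|r_*|\chi)$. Integrating it gives
$$s(\tau)-s_*=O(K^{-0.32}+K^{-0.69}|r_*|d\,\chi).$$
By \eqref{sizes}, and by one more integration for $\tilde f$, it follows that
\begin{equation}\label{rel}
r/r_*-1,\quad\tau-\tau_*,\quad\tilde f-f_*\ =\ O(\epsilon),\qquad \epsilon=K^{-0.3}+K^{-0.69}|r_*|\chi=O(K^{-0.02}).
\end{equation}
This improves the last two inequalities of \eqref{boot}.

By \eqref{eqs} and \eqref{sizes}, the derivatives of $\tilde z^+$, $\tilde z^-$ and $E$ in $\lambda$ are respectively
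$$O(K^{-1}d^{-1}),\qquad O(d^{-2}),\qquad O(K^{-1/2}d^{-5/2}),$$
with constants independent of $C_1$. Hence $\tilde z^+=O(K^{-1}\log K)$ and $\tilde z^-=O(1/\log K)$. Also $E=O(|r_*|^{-3})$ as long as $\chi=0$.

It remains to bound $E$ for $\chi=1$. In the equation for $E$, replace the solution by the reference solution, for which $\Lambda=1$ and $\zeta=0$. By \eqref{rel}, the integrated error is
$$O\Bigl(\int K^{-1/2}d^{-5/2}\bigl(\epsilon+|\zeta|+|\Lambda-1|\bigr)d\lambda\Bigr)=O(K^{-0.8}).$$
Extending the resulting integral up to $\lambda=s_0$ costs $O(|r_*|^{-3})$. Along the reference solution the integrand is $\beta m_2(dU/dt-\partial_\lambda U)\,dt$. The first term contributes $O(K^{-2})$. In the second, expand
$$\partial_\lambda U=\sum_{n\ne0}u_n(r_*)e^{\ii n\lambda},\qquad u_n=O(|r_*|^{-3}e^{-\sigma|n|}).$$
For each $n$, shift the path by $\frac\ii5\operatorname{sign}(n)\log K$. This keeps $s_*$ in $\mathcal S$ and gains a factor $K^{-1/5}$. The vertical ends contribute $O(K^{-2})$, and $\int|r_*|^{-3}|d\lambda|=O(K^{-1/2})$ on the shifted path. So the second term contributes $O(K^{-0.7})$. Altogether
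$$E=O(|r_*|^{-3})+O(K^{-0.7}),$$
where the first constant is independent of $C_1$. This proves \eqref{boot}.

At $\lambda=s_0$ the solution lies in $\mathcal B^+$, and its osculating true anomaly is $\tilde f+o(1)$. We have thus extended $\tilde S$ holomorphically to \eqref{dom}, with $\tilde S-\mathrm{id}=O(K)$. Near $\Im\varphi=-K/2$ the extension agrees with the map of Proposition \ref{upper}. Indeed, there $f_0$ is bounded and $\zeta$ is small, so one contour can be deformed into the other. The proof of \eqref{per} applies to the extension as well.

\subsection{The main term}
For a planar binary with $\Lambda=1$ we have
$$x_1\pm\ii x_2=e^{\pm\ii\lambda}-\tfrac32\zeta_1^\pm+\tfrac12\zeta_1^\mp e^{\pm2\ii\lambda}+O(\zeta^2),$$
$$r^3U=\tfrac14|x|^2+\tfrac38\bigl((x_1+\ii x_2)^2+(x_1-\ii x_2)^2\bigr)+O(1/r).$$
Hence, at $\zeta=0$,
$$\frac{\partial U}{\partial\zeta_1^+}=r^{-3}\Bigl(-\frac98e^{\ii\lambda}-\frac14e^{-\ii\lambda}+\frac38e^{-3\ii\lambda}\Bigr)+O(r^{-4}).$$
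In the equation \eqref{eqs} for $\tilde z_1^-$, replace the solution by the reference solution. The integrated error is $O(\int d^{-2}(\epsilon+|\zeta|+|\Lambda-1|)d\lambda)=O(K^{-0.3})$. Expand the remaining integrand in powers of $e^{\ii\lambda}$. For the harmonics $n\le0$, shift the path down by $K/4$; they contribute $O(1/K)$. For the harmonics $n\ge1$ of the term $O(r^{-4})$, shift it up by $\frac15\log K$; they contribute $O(K^{-1/6-1/5})$. Since $\lambda=\varphi+t-f$, what is left is
$$\frac94\ii m_2e^{\ii\varphi}\int r_0^{-3}e^{\ii t-2\ii f}dt=\frac94\ii m_2e^{\ii\varphi}\,\frac{3K_0}{2q_0^3}\int\frac{e^{\ii t(\tau)}}{(1+\ii\tau)^4}\,d\tau .$$
Complete the path by two vertical half-lines going up in the $t$-plane, at a cost $O(K^{-2})$. The only singularity in $\tau$ is the pole at $\ii$, and the path passes below it. So we may deform the path into the line $\tau=\ii+(3K_0/2)^{-1/2}X$, $\Im X=-1$. On this line,
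$$\ii t=-K_0-X^2+\ii C K_0^{-1/2}X^3$$
with a real constant $C$, and $\Re(\ii X^3)=O(|X|^2)$. By dominated convergence the last integral is equivalent to
$$\Bigl(\frac{3K_0}2\Bigr)^{3/2}e^{-K_0}\int X^{-4}e^{-X^2}dX=\frac{4\sqrt\pi}3\Bigl(\frac{3K_0}2\Bigr)^{3/2}e^{-K_0}.$$
Therefore the final averaged element satisfies
$$(z')_1^-=(1+o(1))\,\mathfrak m\,e^{\ii\varphi}+O(K^{-0.3}),\qquad|\mathfrak m|\asymp K^{1/2}e^{-K_0},$$
where $\mathfrak m$ does not depend on $\varphi$. On the line $\Im\varphi=-y_*$ the main term has size $K^{-1/4}$, and it dominates the error. We compute the first Fourier coefficient on this line and move to the real axis by \eqref{per}. This coefficient is $(1+o(1))\mathfrak m$. So at $(I,z)=(1,0)$,
$$\sup_{\varphi\in\R}|\partial_\varphi z'|\ge e^{-K}.$$

\subsection{Conclusion}
The map $S$ is symplectic, so $\{z',I'\}=0$. By Propositions \ref{legs} and \ref{upper}, $\partial_II'=1+o(1)$, $\partial_Iz'=O(K)$ and $\partial_zz'=O(1)$. The vanishing of the bracket thus gives, at $(I,z)=(1,0)$,
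$$|\partial_\varphi z'|\le CK\bigl(|\partial_\varphi I'|+|\partial_zI'|\bigr)\le C'K\Bigl(\sup_{Z_1}|w_+(1,\cdot)|+e^{-3K/2}\Bigr).$$
Here we used that $w_+(1,\cdot)$ and $w_-(1,\cdot)$ have the same supremum on $Z_1$. Proposition \ref{lower} follows. \qed

\section{A Lemma on Holomorphic Functions}\label{app:holo}

\begin{lem}\label{holo}
Let $F=F_K$ be holomorphic on $Z_5$, with $\sup_{Z_5}|F|\le e^{o(K)}$ and $\sup_{Z_1}|F|\ge e^{-o(K)}$. Let $B,\delta>0$. Then every $z\in\cZ_0$ outside a set of measure $o(1)$ satisfies $|F(z)|\ge e^{-\delta K}$ and
$$|F(z+z_1)/F(z)-1|\le\delta\qquad\text{for all complex }z_1\text{ with }|z_1|\le B/K .$$
\end{lem}
\begin{proof}
We may normalize $\sup_{Z_5}|F|=1$.

\emph{One variable.} Let $F$ be holomorphic with $|F|\le1$ for $|x|<4$, and suppose $\log|F(x_0)|\ge-n$ at some point with $|x_0|\le1$. By the inequalities of Jensen and Harnack,
$$F=e^{F_1}\prod_j(x-x_j),$$
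with $O(n)$ factors, and with $\Re F_1=O(n)$ and $F_1'=O(n)$ for $|x|\le2$. In particular
\begin{equation}\label{L1}
\int_{-1}^1\bigl|\log|F|\bigr|\,dx=O(n).
\end{equation}
Now suppose that $n=o(K)$. The real points within $2B/K$ of some $x_j$ have measure $o(1)$. On the remaining real points, $\sum|x-x_j|^{-2}$ has integral $O(nK)$. Moreover, the set of real $x$ with $|\sum(x-x_j)^{-1}|>t$ has measure $O(n/t)$ \cite[Section 5.6]{BE}. So outside a set of measure $o(1)$ these two sums are $o(K^2)$ and $o(K)$ respectively. Expanding the logarithm, we get at such points
\begin{equation}\label{ratio}
F(x+x')/F(x)=1+o(1)\qquad\text{for complex }x'\text{ with }|x'|\le B/K .
\end{equation}

\emph{Several variables.} Apply the three circles theorem along a chain of balls. It shows that $\sup|F|\ge e^{-o(K)}$ on each fixed small polydisc centred in $\cZ_0$. Applying \eqref{L1} to the four coordinates in turn, we find that $\log|F|$ has norm $o(K)$ in $L^1$ on a real neighborhood of $\cZ_0$. This proves the first assertion.

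Fix a real unit vector $\mathsf e$, and cover $\cZ_0$ by finitely many boxes made of short segments parallel to $\mathsf e$. Outside a set of measure $o(1)$, each segment contains a point with $\log|F|\ge-o(K)$. So \eqref{ratio} holds in the direction $\mathsf e$ for all $z$ outside a set of measure $o(1)$, uniformly in $\mathsf e$. By Fubini's theorem, for all $z$ outside a set of measure $o(1)$, it holds for at least half of the directions.

For such a point $z$, write $F(z+z_1)/F(z)-1=\sum_{j\ge1}p_j(z_1)$, with $p_j$ homogeneous of degree $j$. Cauchy's inequality gives $|p_j|\le o(1)(K/B)^j$ on a cone which fills half of the real unit ball. By the Remez inequality in several variables \cite{BG}, and the Bernstein--Walsh inequality, a polynomial of degree $j$ is bounded on the complex unit ball by $C^j$ times its supremum on any such set. Hence $\sum|p_j(z_1)|=o(1)$ for $|z_1|\le B/(2CK)$. Since $B$ is arbitrary, the lemma follows.
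\end{proof}

\begin{thebibliography}{99}
\bibitem{A} V.~I. Arnold, The Sturm theorems and symplectic geometry, \emph{Funct. Anal. Appl.} 19 (1985), 251--259.
\bibitem{BDZ} A.~Blumenthal, J.~De Simoi and K.~Zhang, Diffusion limit for a slow-fast standard map, \emph{Comm. Math. Phys.} 374 (2020), 187--210.
\bibitem{BE} P.~Borwein and T.~Erd\'elyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.
\bibitem{BHS} H.~W. Broer, G.~B. Huitema and M.~B. Sevryuk, \emph{Quasi-Periodic Motions in Families of Dynamical Systems}, Lecture Notes in Math. 1645, Springer, 1996.
\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973), 345--356.
\bibitem{F} J.~F\'ejoz, Quasiperiodic motions in the planar three-body problem, \emph{J. Differential Equations} 183 (2002), 303--341.
\bibitem{Fe} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, second edition, Wiley, 1971.
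\bibitem{GK} J.~Galante and V.~Kaloshin, Destruction of invariant curves in the restricted circular planar three-body problem by using comparison of action, \emph{Duke Math. J.} 159 (2011), 275--327.
\bibitem{GMPS} M.~Guardia, P.~Mart\'in, J.~Paradela and T.~M. Seara, Hyperbolic dynamics and oscillatory motions in the 3 body problem, arXiv:2207.14351.
\bibitem{GMS} M.~Guardia, P.~Mart\'in and T.~M. Seara, Oscillatory motions for the restricted planar circular three body problem, \emph{Invent. Math.} 203 (2016), 417--492.
\bibitem{H} D.~C. Heggie, Binary evolution in stellar dynamics, \emph{Mon. Not. R. Astron. Soc.} 173 (1975), 729--787.
\bibitem{JM} W.~H. Jefferys and J.~Moser, Quasi-periodic solutions for the three-body problem, \emph{Astron. J.} 71 (1966), 568--578.
\bibitem{LZ} M.~L. Lidov and S.~L. Ziglin, Non-restricted double-averaged three body problem in Hill's case, \emph{Celestial Mech.} 13 (1976), 471--489.
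\bibitem{MMS} R.~S. MacKay, J.~D. Meiss and J.~Stark, Converse KAM theory for symplectic twist maps, \emph{Nonlinearity} 2 (1989), 555--570.
\bibitem{MA} R.~A. Mardling and S.~J. Aarseth, Tidal interactions in star cluster simulations, \emph{Mon. Not. R. Astron. Soc.} 321 (2001), 398--420.
\bibitem{MK} J.~Mushkin and B.~Katz, A simple random-walk model explains the disruption process of hierarchical, eccentric 3-body systems, arXiv:2005.03669.
\bibitem{N1} A.~I. Neishtadt, The separation of motions in systems with rapidly rotating phase, \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.
\bibitem{N2} A.~I. Neishtadt, On the accuracy of persistence of adiabatic invariant in single-frequency systems, \emph{Regul. Chaotic Dyn.} 5 (2000), 213--218.
\bibitem{P} T.~Y. Petrosky, Chaos and cometary clouds in the solar system, \emph{Phys. Lett. A} 117 (1986), 328--332.
\bibitem{QL} Y.~Qin and Y.~Li, The $N$-body problem with arbitrary masses: invariant tori via a nested critical point framework, arXiv:2612.45189.
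\bibitem{RH} A.~Roy and M.~Haddow, Energy change in a hard binary due to distant encounters, \emph{Celestial Mech. Dynam. Astronom.} 87 (2003), 411--435.
\bibitem{Sev} M.~B. Sevryuk, \emph{Reversible Systems}, Lecture Notes in Math. 1211, Springer, 1986.
\bibitem{S} I.~I. Shevchenko, Chaotic zones around gravitating binaries, \emph{Astrophys. J.} 799 (2015), 8; arXiv:1405.3788.
\bibitem{Z} L.~Zhao, Quasi-periodic solutions of the spatial lunar three-body problem, \emph{Celestial Mech. Dynam. Astronom.} 119 (2014), 91--118; arXiv:1308.5529.
\end{thebibliography}

\end{document}
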